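\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\newcommand{\R}{{\mathbf R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\jb}[1]{\langle #1 \rangle}
\newcommand{\Ob}{{\mathcal O}}
\newcommand{\lam}{\lambda}
\newcommand{\vp}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Nonlinear dissipation in an exterior domain]
{The critical order of nonlinear dissipation for wave equations in an exterior domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35L71, 35L20, 35B40, 35P25}

\begin{document}
\maketitle

\begin{abstract}
We study the exterior problem for $(\pa_t^2-\Delta)u=-|\pa_t u|^{p-1}\pa_t u$ in $n\ge2$ space dimensions, with no restriction on the size of the data or on the shape of the obstacle. We show that every finite energy solution is asymptotically free, and that the energy of all solutions tends to zero if and only if $p\le 1+2/(n-1)$. This closes the gap left by Mochizuki and Motai, and includes the critical cubic case in two dimensions. For a general monotone dissipation the dividing line is an integral of Dini type. Outside a star-shaped obstacle we also obtain decay rates for large data.
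\end{abstract}

\hspace{7mm}
{\it Keywords}. Exterior problem, Nonlinear wave equation, Energy decay, Critical exponent

\section{Introduction and statement of main results}

Let $n\ge2$, and let $\Omega\subset\R^n$ be a connected open set whose complement $\Ob$, the obstacle, is compact and has smooth boundary. We allow $\Ob=\emptyset$. We study the mixed problem
\begin{align}
\label{eq}
& \Box u:=(\pa_t^2-\Delta)u=-g(\pa_t u), & (t,x)\in(0,\infty)\times\Omega,\\
\label{bc}
& u=0 \quad(\text{or } \pa_\nu u=0), & (t,x)\in(0,\infty)\times\pa\Omega,\\
\label{id}
& u(0,x)=\phi(x),\quad \pa_t u(0,x)=\psi(x), & x\in\Omega,
\end{align}
where $\nu$ is the outer unit normal of $\Omega$. The model is $g(s)=|s|^{p-1}s$ with $p>1$. More generally, $g$ may be any continuous, odd, nondecreasing function with
\begin{equation}\label{g}
0<g(2s)\le Cg(s)\quad(s>0),\qquad g(s)=O(|s|)\quad(s\to0).
\end{equation}
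Put $E[u](t)=\frac12\int_\Omega(|\pa_t u|^2+|\nabla u|^2)\,dx$. By a {\it solution} of \eqref{eq}--\eqref{id} we mean a finite energy solution in the sense of section 2 such that
\begin{equation}\label{ei}
E[u](t)+\int_0^t\!\!\int_\Omega g(\pa_t u)\,\pa_t u\,dx\,ds\le E[u](0),\qquad t\ge0 .
\end{equation}
The monotonicity method of Lions and Strauss \cite{LS} gives a unique solution for all data of finite energy.

Free waves decay like $t^{-(n-1)/2}$. A nonlinearity of order $p$ in the first derivatives is therefore expected to have a long range effect exactly when
\[
p\le p_c:=1+\frac2{n-1}.
\]
For small smooth data and non-trapping obstacles, the exterior problem has been studied extensively since Shibata and Tsutsumi \cite{ST}; see for instance \cite{KSS,Wang,Shao}. In two dimensions, where $p_c=3$, Kubo \cite{Kubo12} proved that cubic problems outside a star-shaped obstacle have solutions up to the time $\exp(C\ve^{-2})$, $\ve$ being the size of the data. The example $\Box u=(\pa_t u)^3$ shows that this is optimal. Quadratic problems in two dimensions are treated in \cite{HYY,HYY2,DHY,HY}.

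With the opposite sign, as in \eqref{eq}, all solutions are global. One can then ask whether $p_c$ is the true threshold for {\it all} data and {\it all} obstacles: does the dissipation remove the whole energy precisely when $p\le p_c$\,? For $\Omega=\R^n$, Mochizuki and Motai \cite{MM} proved that the energy tends to zero for $p$ up to $1+2/n$, and that it need not do so for $p>p_c$. Todorova and Yordanov \cite{TY} obtained polynomial decay in a part of the first range, and Daoulatli \cite{Da} treated exterior domains in that range. Asymptotic freedom was established under additional hypotheses in \cite{MoM,Mat}. For $n=2$, $p=3$, $\Omega=\R^2$ and small data in $C_0^\infty$, the asymptotic behavior was found in \cite{Kubo07,KMuS,KMaS}; in particular $E[u](t)=O((\log t)^{-a})$ for every $a<1/2$ by \cite{KMaS}. To our knowledge, the range
\begin{equation}\label{gap}
1+\frac2n<p\le1+\frac2{n-1}
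\end{equation}
has remained open for large data, even without an obstacle. The aim of this paper is to answer the question completely.

\begin{theorem}\label{main}
Let $n\ge2$, let $g$ be as above, and impose either of the boundary conditions \eqref{bc}. No geometric assumption is made on $\Ob$.

\noindent{\rm (i)} For every solution $u$ of \eqref{eq}--\eqref{id} there is a finite energy solution $u_+$ of $\Box u_+=0$, with the same boundary condition, such that $E[u-u_+](t)\to0$ as $t\to\infty$.

\noindent{\rm (ii)} If
\begin{equation}\label{dini}
\int_0^1\frac{g(s)}{s^{1+p_c}}\,ds=\infty,
\end{equation}
then $E[u](t)\to0$ as $t\to\infty$ for every solution $u$.

\noindent{\rm (iii)} If the integral in \eqref{dini} is finite and $u^\ve$ has the data $\ve(\phi,\psi)$, then $\ve^{-1}u^\ve_+$ converges in the energy norm, as $\ve\to0$, to the solution of the linear problem with data $(\phi,\psi)$. In particular, for nonzero data and small $\ve>0$ the energy of $u^\ve$ does not tend to zero.
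\end{theorem}

For $g(s)=|s|^{p-1}s$, \eqref{dini} means $p\le p_c$. An integral of the same type decides small data global existence for non-dissipative equations; see Shao \cite{Shao} and the references there.

For star-shaped obstacles, the setting of \cite{Kubo12}, we also have rates in the range \eqref{gap}. Let
\[
J(t)=1+\int_0^t(1+s)^{-(n-1)(p-1)/2}\,ds .
\]

\begin{theorem}\label{rate}
Let $\Ob$ be star-shaped or empty, impose the Dirichlet condition, and let $g(s)=|s|^{p-1}s$ with $p$ satisfying \eqref{gap}. Assume that $\phi\in H^2\cap H_0^1$ and $\psi\in H^1_0$ vanish for $|x|\ge R_0$. Then
\begin{equation}\label{rate1}
E[u](t)\le CJ(t)^{-a}\qquad\text{for every}\quad 0<a<\frac n2-\frac1{p-1},
\end{equation}
where $C$ depends only on $\Omega$, $p$, $a$, $R_0$ and a bound for $\|\phi\|_{H^2}+\|\psi\|_{H^1}$.
\end{theorem}

Thus the decay is polynomial for $p<p_c$. For $p=p_c$ it is $O((\log t)^{-a})$ for every $a<1/2$, so the rate of \cite{KMaS} holds for large data and with an obstacle. We do not claim that the range of $a$ is optimal. However, \eqref{rate1} is false for $a>2/(p-1)$ (see the end of section 5), and hence the logarithm cannot be replaced by a power when $p=p_c$.

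Let us explain the proof of Theorem \ref{main} for a pure power. The inequality \eqref{ei} says that $\pa_t u\in L^q$ and $\Box u\in L^{q'}$ in space-time, where $q=p+1$ and $1/q+1/q'=1$. H\"older's inequality on the solid light cone then leads to the exponent $1+2/n$. To reach $p_c$ one has to know that the energy stays in a layer of bounded width along the cone. The main idea is to forget the relation between $\Box u$ and $\pa_t u$, and to keep only these two integrability properties. They are linear in $u$, and they turn out to be sufficient.

\begin{theorem}\label{lin}
Let $\Phi$ be a convex function on $[0,\infty)$ with $\Phi(0)=0$ and
\begin{equation}\label{Y}
0<\Phi(2s)\le C\Phi(s)\quad(s>0),\qquad \Phi(s)=O(s^2)\quad(s\to0),
\end{equation}
and let $\Phi^*$ be its convex conjugate. Let $u$ be a finite energy solution of $\Box u=F$ with \eqref{bc}. Assume that, on $(0,\infty)\times\Omega$,
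\[
\pa_t u\in L^\Phi,\qquad F\in L^{\Phi^*}.
\]
Then $E[u-u_+](t)\to0$ for some finite energy solution $u_+$ of the homogeneous problem. If moreover
\begin{equation}\label{D}
\int_1^\infty\Phi\bigl(t^{-(n-1)/2}\bigr)\,t^{n-1}\,dt=\infty,
\end{equation}
then $E[u](t)\to0$.
\end{theorem}

In particular, if $2\le q\le 2n/(n-1)$, then $\pa_t u\in L^q$ and $\Box u\in L^{q'}$ force the energy to tend to zero. Since no monotonicity is needed, Theorem \ref{lin} also applies to any solution of a system $\Box u=F$ which satisfies the energy inequality together with $|F|\le C|\pa_t u|^p$ and $F\cdot\pa_t u\le-c|\pa_t u|^{p+1}$. It gives information on the other sign as well, including $\Box u=(\pa_t u)^3$ in two dimensions.

\begin{corollary}\label{anti}
Let $g$ be as above and satisfy \eqref{dini}. Let $u$ be a global finite energy solution of $\Box u=g(\pa_t u)$ with \eqref{bc}, such that $g(\pa_t u)\pa_t u$ is integrable on $(0,T)\times\Omega$ for every $T$. Then either $E[u]\equiv0$ or $E[u](t)\to\infty$.
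\end{corollary}

The hypotheses of Theorem \ref{lin} are preserved by every operator which commutes with the free flow and is bounded on $L^1$ and $L^\infty$. Moreover, they control the energy uniformly in time. We may therefore discard very low and very high frequencies, and this is why trapping plays no role. On a compact frequency band the wave operator of the obstacle is bounded on $L^1$ and $L^\infty$, an elementary analogue of Yajima's theorem \cite{Ya}; this removes the obstacle. We then discard high angular momenta. For each remaining spherical harmonic, a translation representation in the spirit of Lax and Phillips \cite{LP} turns the equation into a transport equation on the line. Its weighted bounds resemble those of Garrig\'os and Seeger \cite{GS} for Hankel multipliers.

The paper is arranged as follows. Section 2 fixes the notation, and section 3 contains kernel estimates. In section 4 we prove Theorem \ref{lin}. Theorem \ref{main} and Corollary \ref{anti} are deduced in section 5. Section 6 is devoted to Theorem \ref{rate}.

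\section{Notation}

We put $\jb{x}=(1+|x|^2)^{1/2}$, $r=|x|$, $\pa=(\pa_t,\nabla)$ and
\[
\kappa=\frac{n-1}2 .
\]
The norm and the inner product of $L^2$ in the space variable are $\|\cdot\|$ and $(\cdot,\cdot)$. We write $B_R=\{|x|<R\}$ and $\Omega_R=\Omega\cap B_R$. After a change of scale, $\Ob\subset B_1$. We fix $\zeta\in C_0^\infty(B_2)$ with $\zeta=1$ on $B_1$; if $\Ob=\emptyset$, we take $\zeta=0$.

Let $\Lambda$ be the nonnegative square root of $-\Delta$ in $L^2(\Omega)$ with the chosen boundary condition. It is injective and preserves real functions. Let $\mathcal H$ be the completion of its domain $D(\Lambda)$ for the norm $\|\nabla\cdot\|$, so that $\Lambda:\mathcal H\to L^2(\Omega)$ is unitary. For a real function $u$ we always write
\[
v=\pa_t u,\qquad U=v+i\Lambda u,\qquad\text{so that}\quad E[u]=\tfrac12\|U\|^2 .
\]
Let $F\in L^1+L^2$ on $(0,T)\times\Omega$ for every $T$. We call $u$ a {\it finite energy solution} of $\Box u=F$ if $(u,v)$ is weakly continuous with values in $\mathcal H\times L^2(\Omega)$ and
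\[
\frac d{dt}(v,z)+(\nabla u,\nabla z)=(F,z)\qquad\text{for all } z\in D(\Lambda)\cap L^1\cap L^\infty .
\]
For $F=0$ this means $U(t)=e^{it\Lambda}U(0)$. Hence the conclusions of Theorem \ref{lin} say that $e^{-it\Lambda}U(t)$ converges in $L^2(\Omega)$, and that the limit is zero under \eqref{D}.

Let $\Phi$ be as in Theorem \ref{lin} and $\Phi^*(s)=\sup_{\sigma\ge0}(s\sigma-\Phi(\sigma))$. The Orlicz space $L^\Phi$ carries the norm $\|f\|_\Phi=\inf\{c>0;\int\Phi(|f|/c)\le1\}$, and $L^{\Phi^*}$ is defined likewise. The reader interested in powers may take $L^\Phi=L^{q}$ and $L^{\Phi^*}=L^{q'}$ throughout. We use the following standard facts (see \cite{RR}). First,
\begin{equation}\label{hol}
\int|fh|\le2\|f\|_\Phi\|h\|_{\Phi^*}.
\end{equation}
Second, by the doubling property in \eqref{Y}, $f\in L^\Phi$ if and only if $\int\Phi(|f|)<\infty$, and $C_0^\infty$ is dense in $L^\Phi$. Third, by the second condition in \eqref{Y}, we have continuous embeddings
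\begin{equation}\label{emb}
L^2\cap L^\infty\subset L^\Phi,\qquad L^{\Phi^*}\subset L^1+L^2 .
\end{equation}

An integral operator $K$ between two measure spaces is called a {\it Schur operator} if the integrals of $|K(y,x)|$ in each variable are bounded by a constant $A$. Jensen's inequality then gives $\int\Phi(|Kf|/A)\le\int\Phi(|f|)$, and the same for $\Phi^*$. Hence a Schur operator acting in $x$, or in $t$, has norm at most $A$ on the space-time spaces $L^\Phi$ and $L^{\Phi^*}$.

\section{Preliminaries}

We begin with a known estimate for spectral multipliers. A proof is included in Appendix A.

\begin{lemma}\label{mult}
Let $\chi\in C_0^\infty(\R)$ be even. Then for all $\lam>0$ the kernel of $\chi(\Lambda/\lam)$ is bounded by $C\lam^n\jb{\lam(x-y)}^{-n-1}$, with $C$ independent of $\lam$.
\end{lemma}

In particular $\vp(\Lambda)$ is a Schur operator for $\vp\in C_0^\infty(0,\infty)$, and it maps $L^1+L^2$ into $L^2\cap L^\infty$.

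\begin{lemma}\label{osc}
Let $I\subset(0,\infty)$ be compact, and let $a(\lam,\omega)$ be a smooth function supported in $I\times S^{n-1}$. Then for every $N$, $s\in\R$ and $y\in\R^n$,
\begin{equation}\label{osc1}
\Bigl|\int_0^\infty\!\!\int_{S^{n-1}}e^{i\lam(s+y\cdot\omega)}a(\lam,\omega)\,d\omega\,d\lam\Bigr|
\le C\jb{y}^{-\kappa}\jb{|s|-|y|}^{-N},
\end{equation}
where $C$ depends only on $I$, $N$ and bounds for finitely many derivatives of $a$.
\end{lemma}

\begin{proof}
By stationary phase, the integral over the sphere equals
\[
\jb{y}^{-\kappa}\sum_\pm e^{\pm i\lam|y|}a_\pm(\lam,y),
\]
where $a_\pm$ vanish for $\lam\notin I$, and $\pa_\lam^ka_\pm$ are bounded uniformly in $y$ for each $k$. Now integrate by parts $N$ times in $\lam$.
\end{proof}

Next we recall the eigenfunction expansion for an exterior domain. Let $R(\lam)=(\Lambda^2-(\lam+i0)^2)^{-1}$ be the outgoing resolvent. For $\xi=\lam\omega$ with $\lam>0$ and $\omega\in S^{n-1}$, we set
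\[
\Theta(x,\xi)=(1-\zeta(x))e^{ix\cdot\xi}+\Theta_1(x,\xi),\qquad
\Theta_1(\cdot,\xi)=-R(\lam)[\Delta,\zeta]e^{ix\cdot\xi}.
\]
The following facts hold for either boundary condition and for every obstacle with connected exterior (see \cite{Sh,Wi} for (a), and \cite{Va} for (b)).
\begin{itemize}
\item[(a)] The transform $\mathcal Ff(\xi)=(2\pi)^{-n/2}\int_\Omega\overline{\Theta(x,\xi)}f(x)\,dx$ is unitary from $L^2(\Omega)$ onto $L^2(\R^n)$, and $\mathcal F\Lambda=|\xi|\mathcal F$.
\item[(b)] As an operator from $L^2_{\rm comp}$ to $H^2_{\rm loc}(\overline\Omega)$, $R(\lam)$ is real analytic in $\lam\in(0,\infty)$.
\end{itemize}
Define $W:L^2(\Omega)\to L^2(\R^n)$ by $\widehat{Wf}=\mathcal Ff$, where the hat is the unitary Fourier transform. Then $W$ is unitary and $W\Lambda=|D|W$, with $|D|=\sqrt{-\Delta}$ in $\R^n$.

\begin{lemma}\label{wave}
{\rm (i)} If $\vp\in C_0^\infty(0,\infty)$, then $W\vp(\Lambda)$ is a Schur operator.

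\noindent{\rm (ii)} If $\mathcal FV_0\in C_0^\infty(\R^n\setminus\{0\})$, then for every $N$
\begin{equation}\label{free}
|e^{it\Lambda}V_0(x)|\le C(1+t)^{-\kappa}\jb{t-|x|}^{-N},\qquad t\ge0,\ x\in\Omega.
\end{equation}
\end{lemma}

\begin{proof}
By (b) and elliptic regularity, $\Theta_1$ is smooth in $(x,\lam,\omega)\in\overline\Omega\times(0,\infty)\times S^{n-1}$. The function $(1-\zeta)\Theta_1$ is an outgoing solution of the Helmholtz equation in $\R^n$. Its right-hand side is supported in $B_2$ and is smooth in all variables. For $|x-z|\ge1$, the free outgoing kernel has the form
\[
e^{i\lam|x-z|}|x-z|^{-\kappa}b(\lam,|x-z|),
\]
where each $\pa_\lam^kb$ is bounded when $\lam$ lies in a compact subset of $(0,\infty)$. Since $|x-z|-|x|$ is bounded for $z\in B_2$, it follows that
\begin{equation}\label{th1}
\Theta_1(x,\lam\omega)=e^{i\lam|x|}\jb{x}^{-\kappa}a(x,\lam,\omega).
\end{equation}
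Here each derivative of $a$ in $(\lam,\omega)$ is bounded, uniformly for $x\in\Omega$ and $\lam$ in a compact set.

The kernel of $W\vp(\Lambda)=\vp(|D|)W$ is
\[
K(y,x)=(2\pi)^{-n}\int\vp(|\xi|)e^{iy\cdot\xi}\,\overline{\Theta(x,\xi)}\,d\xi .
\]
By \eqref{th1} and Lemma \ref{osc} with $s=-|x|$, we get for every $N$
\[
|K(y,x)|\le C\jb{x-y}^{-N}+C\jb{x}^{-\kappa}\jb{y}^{-\kappa}\jb{|x|-|y|}^{-N}.
\]
For large $N$ we have
\begin{equation}\label{schur}
\int_0^\infty\jb{\rho}^{\kappa}\jb{\rho-r}^{-N}d\rho\le C\jb{r}^{\kappa},\qquad r\ge0 .
\end{equation}
Passing to polar coordinates, we obtain (i).

For (ii) we write $e^{it\Lambda}V_0=(2\pi)^{-n/2}\int e^{it|\xi|}\Theta(x,\xi)\mathcal FV_0(\xi)\,d\xi$. By Lemma \ref{osc} and \eqref{th1}, this is $O(\jb{x}^{-\kappa}\jb{t-|x|}^{-N})$ for every $N$. As $1+t\le C\jb{x}\jb{t-|x|}$, we get \eqref{free}.
\end{proof}

\section{Basic estimates}

In this section $\Phi$ satisfies the assumptions of Theorem \ref{lin}. We start on the line.

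\begin{lemma}\label{transport}
Let $f\in C^1([0,\infty)\times\R)$ and $h=(\pa_t+\pa_s)f$. If $f(0,\cdot)\in L^2(\R)$ and $fh\in L^1((0,\infty)\times\R)$, then $f(t,s+t)$ converges as $t\to\infty$, for almost every $s$ and in $L^2(\R_s)$.
\end{lemma}

\begin{proof}
Put $a_s(t)=f(t,s+t)$. Then $m(s)=\int_0^\infty|a_s||a_s'|\,dt$ is integrable on $\R$. If $m(s)<\infty$, then $|a_s(t)|^2$ has a limit. If this limit is zero, then $a_s(t)\to0$. If it is positive, then $a_s'$ is integrable, and $a_s(t)$ again converges. Finally
\[
\sup_{t\ge0}|a_s(t)|^2\le|f(0,s)|^2+2m(s),
\]
so that the dominated convergence theorem applies.
\end{proof}

Next we treat the whole space at bounded frequency.

\begin{proposition}\label{half}
Let $V\in C^1([0,\infty);L^2(\R^n))$, and suppose that $\widehat V(t,\cdot)$ is supported in a fixed compact subset of $\R^n\setminus\{0\}$. Put $G=\pa_tV-i|D|V$. If $V\in L^\Phi$ and $G\in L^{\Phi^*}$ on $(0,\infty)\times\R^n$, then $e^{-it|D|}V(t)$ converges in $L^2(\R^n)$. Under \eqref{D} the limit is zero.
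\end{proposition}

\begin{proof}
First we reduce the problem to a single spherical harmonic. Let
\[
Q_mf(r\omega)=c_m\int_{S^{n-1}}(1+\omega\cdot\omega')^mf(r\omega')\,d\omega',
\]
where $c_m$ is chosen so that $Q_m1=1$. This is an average in the angular variable, so it is a contraction on $L^2$, $L^\Phi$ and $L^{\Phi^*}$. As $m\to\infty$, $Q_m\to I$ strongly on $L^2$ and on $L^\Phi$, as one checks on $C_0^\infty$. By the Funk--Hecke formula, $Q_m$ is a scalar on the spherical harmonics of each degree, and this scalar vanishes for degrees larger than $m$. In particular $Q_m$ commutes with $|D|$. Differentiating $\|(I-Q_m)V(t)\|^2$ and using \eqref{hol}, we find
\begin{equation}\label{ang}
\sup_{t\ge0}\|(I-Q_m)V(t)\|^2\le\|(I-Q_m)V(0)\|^2+8\|G\|_{\Phi^*}\|(I-Q_m)V\|_\Phi .
\end{equation}
The right-hand side tends to zero as $m\to\infty$. Both assertions of the proposition are stable under limits which are uniform in $t$. It is therefore enough to prove them for the component of $V$ along one normalized spherical harmonic $Y$.

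Take $\vp\in C_0^\infty(0,\infty)$ with $\vp(|D|)V=V$, and define
\[
Tz(s)=\frac1{\sqrt{2\pi}}\int_0^\infty\!\!\int_{S^{n-1}}e^{-is\lam}\vp(\lam)\lam^\kappa\,\widehat z(\lam\omega)\overline{Y(\omega)}\,d\omega\,d\lam,\qquad s\in\R .
\]
Put $f(t,\cdot)=TV(t)$ and $h(t,\cdot)=TG(t)$. Then $f\in C^1$ and
\[
(\pa_t+\pa_s)f=h,\qquad f(t,\cdot+t)=Te^{-it|D|}V(t).
\]
By Plancherel's theorem, the component of $e^{-it|D|}V(t)$ along $Y$ corresponds isometrically to $f(t,\cdot+t)\in L^2(\R)$.

By Lemma \ref{osc}, the kernel of $T$ is bounded by $C\jb{x}^{-\kappa}\jb{|s|-|x|}^{-N}$. Hence \eqref{schur} shows that $\jb{s}^{-\kappa}T$ is a Schur operator from $(\R^n,dx)$ to $(\R,\jb{s}^{2\kappa}ds)$. Consequently, for the measure $\jb{s}^{2\kappa}ds\,dt$,
\begin{equation}\label{fh}
\jb{s}^{-\kappa}f\in L^\Phi,\qquad\jb{s}^{-\kappa}h\in L^{\Phi^*}.
\end{equation}
In the product the weights cancel, and \eqref{hol} gives $fh\in L^1(ds\,dt)$. By Lemma \ref{transport}, $f(t,s+t)$ converges to some $f_+(s)$ almost everywhere and in $L^2$. This proves the first assertion.

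By \eqref{fh} and Fubini's theorem,
\[
\int_0^\infty\Phi\bigl(\jb{s+t}^{-\kappa}|f(t,s+t)|\bigr)\jb{s+t}^{2\kappa}\,dt<\infty
\]
for almost every $s$. If $f_+(s)\ne0$ for such an $s$, then the doubling property shows that the integral in \eqref{D} is finite. Hence \eqref{D} implies $f_+=0$.
\end{proof}

We return to $\Omega$. Fix a real even $\chi\in C_0^\infty(\R)$ which equals $1$ near $0$, and put
\[
P_N=\chi(\Lambda/N)-\chi(N\Lambda),\qquad N\ge2 .
\]
Each $P_N$ has the form $\vp(\Lambda)$ with $\vp\in C_0^\infty(0,\infty)$, and $P_N\to I$ strongly on $L^2(\Omega)$.

\begin{lemma}\label{approx}
Let $0<T\le\infty$, and let $u$ be a finite energy solution of $\Box u=F$ with $v\in L^\Phi$ and $F\in L^{\Phi^*}$ on $(0,T)\times\Omega$. Then
\begin{gather}
\label{enid}
E[u](t)=E[u](0)+\int_0^t(F,v)\,ds,\qquad 0\le t<T,\\
\label{unif}
\lim_{N\to\infty}\ \sup_{0\le t<T}\|U(t)-P_NU(t)\|=0 .
\end{gather}
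\end{lemma}

\begin{proof}
By Lemma \ref{mult}, the $P_N$ are uniformly bounded on $L^\Phi$ and on $L^{\Phi^*}$. We claim that
\begin{equation}\label{strong}
\|P_Nv-v\|_\Phi\to0 .
\end{equation}
By density it suffices to prove this with $v$ replaced by $z\in C_0^\infty((0,T)\times\Omega)$. With $\vp(\mu)=\mu^{-2}(\chi(\mu)-\chi(2\mu))$ we have
\[
z-\chi(\Lambda/N)z=-\sum_{k\ge1}(2^kN)^{-2}\vp\bigl(\Lambda/(2^kN)\bigr)\Delta z,
\]
which is $O(N^{-2})$ in $L^\Phi$ by Lemma \ref{mult}. The same lemma shows that $\chi(N\Lambda)z\to0$ in $L^2\cap L^\infty$, hence in $L^\Phi$ by \eqref{emb}. This proves \eqref{strong}.

Let $P=\vp(\Lambda)$ with any real $\vp\in C_0^\infty(0,\infty)$. For $z\in C_0^\infty(\Omega)$, $Pz$ is an admissible test function. Therefore
\begin{equation}\label{loc}
\pa_tPU=i\Lambda PU+PF,
\end{equation}
where $PF\in L^1_tL^2_x+L^2_tL^2_x$ by \eqref{emb}. Since $PF$ is real and $\operatorname{Re}PU=Pv$, we obtain
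\begin{equation}\label{locen}
\|PU(t)\|^2=\|PU(0)\|^2+2\int_0^t(PF,Pv)\,ds .
\end{equation}
Taking $P=P_N$ and using \eqref{hol} and \eqref{strong}, we get \eqref{enid}. Taking $P=P_M-P_N$ and letting $M\to\infty$, we get
\[
\|(I-P_N)U(t)\|^2\le\|(I-P_N)U(0)\|^2+C\|F\|_{\Phi^*}\|(I-P_N)v\|_\Phi,
\]
with $C$ independent of $t$ and $N$. This gives \eqref{unif}.
\end{proof}

Now we can prove the linear theorem.

\begin{proof}[Proof of Theorem \ref{lin}]
By \eqref{unif} it suffices to prove the assertions for $P_NU$ with $N$ fixed. By \eqref{enid}, $U$ is bounded in $L^2(\Omega)$. Hence \eqref{loc} shows that $P_NU$ is uniformly continuous on $[0,\infty)$ with values in $L^2(\Omega)$. Take $\rho\in C_0^\infty(0,1)$ with $\int\rho=1$, and put
\[
U_1(t)=\int\rho(s)P_NU(t+\delta s)\,ds .
\]
Then $U_1\to P_NU$ uniformly in $t$ as $\delta\to0$. So it suffices to treat $U_1$ with $\delta$ fixed.

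Define $v_1$ and $F_1$ from $v$ and $F$ in the same way. Then $U_1$ is smooth in $t$ with values in $L^2(\Omega)$, and
\[
\pa_tU_1=i\Lambda U_1+F_1,\qquad v_1=\operatorname{Re}U_1 .
\]
The functions $v_1$ and $\pa_tv_1$ belong to $L^\Phi$, and $F_1\in L^{\Phi^*}$. Since $F\in L^1+L^2$, the smoothing in $x$ and $t$ also gives $F_1\in L^2\cap L^\infty\subset L^\Phi$. Choose a real $\vp\in C_0^\infty(0,\infty)$ with $\vp(\Lambda)P_N=P_N$. The real part of the equation reads
\[
\operatorname{Im}U_1=\Lambda^{-1}\vp(\Lambda)(F_1-\pa_tv_1),
\]
and $\Lambda^{-1}\vp(\Lambda)$ is a Schur operator. Therefore $U_1\in L^\Phi$.

Put $V=WU_1=W\vp(\Lambda)U_1$ and $G=WF_1=W\vp(\Lambda)F_1$. Then $\pa_tV-i|D|V=G$. By Lemma \ref{wave} (i), $V\in L^\Phi$ and $G\in L^{\Phi^*}$. Thus Proposition \ref{half} applies. Since $e^{-it\Lambda}U_1(t)=W^{-1}e^{-it|D|}V(t)$, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{main}}

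Put $\Phi(s)=\int_0^sg(\sigma)\,d\sigma$. This function satisfies \eqref{Y} by \eqref{g}, and
\begin{equation}\label{Phig}
\Phi(s)\le sg(s)\le\Phi(2s),\qquad\Phi(s)+\Phi^*(g(s))=sg(s),\qquad s\ge0 .
\end{equation}
The substitution $s=\eta(1+t)^{-\kappa}$ gives
\begin{equation}\label{sub}
\int_0^\infty\Phi\bigl(\eta(1+t)^{-\kappa}\bigr)(1+t)^{2\kappa}dt
=\frac{\eta^{1+p_c}}\kappa\int_0^\eta\frac{\Phi(s)}{s^{2+p_c}}\,ds,\qquad\eta>0 .
\end{equation}
Taking $\eta=1$, we see that \eqref{D} is equivalent to \eqref{dini}.

\subsection{Asymptotic freedom and decay}
By \eqref{ei} and \eqref{Phig}, every solution satisfies $v\in L^\Phi$ and $g(v)\in L^{\Phi^*}$ on $(0,\infty)\times\Omega$. Thus (i) and (ii) follow from Theorem \ref{lin}.

Corollary \ref{anti} follows in the same way. By \eqref{enid} we have $E[u](t)=E[u](0)+\int_0^t(g(v),v)\,ds$, so the energy is nondecreasing. If it is bounded, then $v\in L^\Phi$ and $g(v)\in L^{\Phi^*}$ globally in time. Theorem \ref{lin} then shows that the energy tends to zero, and so it vanishes identically.

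\subsection{Non-decay}
To prove (iii) we test against free waves, as in \cite{MM}. Let $U_0=\psi+i\Lambda\phi$. Let $U^\ve$ and $v^\ve$ correspond to $u^\ve$, and put $U^\ve_+=\lim_{t\to\infty}e^{-it\Lambda}U^\ve(t)$. Take $V_0$ with $\mathcal FV_0\in C_0^\infty(\R^n\setminus\{0\})$, and let $V=e^{it\Lambda}V_0$. By \eqref{loc},
\begin{equation}\label{pair}
(U^\ve(t),V(t))-\ve(U_0,V_0)=-\int_0^t(g(v^\ve),V)\,ds .
\end{equation}
We use \eqref{free}, the doubling property, and the inequality $\Phi(\theta s)\le\theta\Phi(s)$ for $0\le\theta\le1$. They show that $\iint\Phi(\eta|V|)\,dx\,dt$ is bounded by a constant times the left-hand side of \eqref{sub}. The integral in \eqref{dini} is now finite, so
\[
\iint\Phi(\eta|V|)\,dx\,dt=O(\eta^{1+p_c})=o(\eta^2),\qquad\eta\to0 .
\]
Comparing $|v^\ve|$ with $\eta|V|$ and using \eqref{Phig}, we have
\[
\eta|g(v^\ve)||V|\le g(v^\ve)v^\ve+\Phi(2\eta|V|).
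\]
Fix $\delta>0$, take $\eta=\ve/\delta$, and use \eqref{ei}. Letting $t\to\infty$ in \eqref{pair}, we get
\[
\limsup_{\ve\to0}\bigl|(\ve^{-1}U^\ve_+-U_0,V_0)\bigr|\le\tfrac12\delta\|U_0\|^2 .
\]
Here $\delta$ is arbitrary, the functions $V_0$ are dense, and $\|\ve^{-1}U_+^\ve\|\le\|U_0\|$. Hence $\ve^{-1}U^\ve_+\to U_0$ weakly, and then strongly. This completes the proof of Theorem \ref{main}.\hfill$\qed$

\vspace{2mm}

The identity \eqref{pair} also gives the limitation stated after Theorem \ref{rate}. Let $g(s)=|s|^{p-1}s$ and $q=p+1$. Fix nonzero data, and fix $V_0$ as above with $(U_0,V_0)\ne0$. By \eqref{free} we have $\int_0^t\!\int|V|^q\le CJ(t)$. So the right-hand side of \eqref{pair} is bounded by $C\ve^{2p/q}J(t)^{1/q}$. Choosing $\ve=cJ(t)^{-1/(p-1)}$ with $c$ small, we obtain $E[u^\ve](t)\ge c'J(t)^{-2/(p-1)}$, while the data remain in a bounded set.

\section{Proof of Theorem \ref{rate}}

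Here we do use the structure of the nonlinearity. We assume that $\Ob$ is star-shaped with respect to the origin, so that $x\cdot\nu\le0$ on $\pa\Omega$. We shift the time, so that the data are given at $t_0=R_0+3$. Then
\[
\sigma:=t-r\ge1\quad\text{on the support of }u .
\]
Put $q=p+1$ and
\[
b_0=\frac{n(p-1)}2-1\in(0,1],\qquad S=t\pa_t+x\cdot\nabla,\qquad O_{jk}=x_j\pa_k-x_k\pa_j .
\]
The letter $O$ stands for any of the $O_{jk}$, and $\nabla_{\!\omega}=\nabla-(x/r)\pa_r$. By \eqref{gap} we have $p\le3$, and $H^1_0(\Omega)\subset L^{2p+2\delta}(\Omega)$ for some $\delta>0$.

\subsection{Estimates of the generalized energy}
In this subsection we prove
\begin{equation}\label{vf}
\|\pa u\|+\|\pa^2u\|\le C,\qquad\|\pa Su\|+\|\pa Ou\|\le C\log t .
\end{equation}
To justify the computations, we first replace $g$ by the $C^1$ function $g_M$ which equals $g$ on $[-M,M]$ and is affine on the two remaining half-lines. As $g_M$ is Lipschitz, the solution satisfies $u\in C_t(H^2\cap H^1_0)$ and $v\in C_tH_0^1$. Moreover $F=-g_M(v)$ has first derivatives in $L^\infty_{\rm loc}L^2$. The constants below do not depend on $M$.

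The energy identity for $\Lambda u$ is
\[
\frac12\frac d{dt}\bigl(\|\nabla v\|^2+\|\Delta u\|^2\bigr)=-\int g_M'(v)|\nabla v|^2dx .
\]
We combine it with \eqref{ei}, the Sobolev inequality, the equation, and the elliptic estimate $\|\nabla^2u\|\le C(\|\Delta u\|+\|\nabla u\|)$. This gives
\begin{equation}\label{h2}
\|\pa u\|+\|\pa^2u\|+\||v|^p\|+\iint g_M'(v)|\nabla v|^2\,dx\,dt\le C .
\end{equation}
In addition, $\||v|^p1_{\{|v|>M\}}\|\le CM^{-\delta}$.

Put $\gamma=(2-p)/(p-1)$ and
\[
w=Su+\gamma u,\qquad w_1=\zeta(x\cdot\nabla u+\gamma u).
\]
On $\pa\Omega$ we have $\pa_tw=\pa_tw_1=(x\cdot\nu)\pa_\nu v$ and $\pa_\nu w-\pa_\nu w_1=t\pa_\nu v$. So the boundary terms in the energy identities for $w$ and $w_1$ differ by $t\int_{\pa\Omega}(x\cdot\nu)|\pa_\nu v|^2dS\le0$; this sign was exploited in \cite{KSS}. Hence
\begin{equation}\label{ww}
\Bigl[E[w]-E[w_1]\Bigr]_{t_0}^t\le\int_{t_0}^t\bigl\{(\Box w,\pa_tw)-(\Box w_1,\pa_tw_1)\bigr\}\,ds .
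\end{equation}
To be precise, one applies this linear argument to a mollification of $u$ in time, which takes values in $H^3$ by elliptic regularity. Then one passes to the limit in \eqref{ww}.

Since $2+\gamma=p(1+\gamma)$, we have
\[
\Box w=(S+2+\gamma)F=-g_M'(v)\pa_tw+(1+\gamma)\bigl(vg_M'(v)-pg_M(v)\bigr).
\]
The first term on the right has the good sign. The second vanishes for $|v|\le M$, and its norm is at most $CM^{-\delta}$.

By \eqref{h2} and the Poincar\'e inequality in $\Omega_2$, we have $E[w_1]\le C$ and
\[
\Box w_1=-\zeta g_M'(v)\,x\cdot\nabla v+h,\qquad\|h\|\le C .
\]
As $\pa_tw_1=\zeta(x\cdot\nabla v+\gamma v)$ and $|vg_M'(v)|\le p|v|^p$, it follows that
\[
|(\Box w_1,\pa_tw_1)|\le C\int g_M'(v)|\nabla v|^2dx+C\|\nabla v\|_{L^2(\Omega_2)} .
\]
The identity $t\nabla v=\nabla w-(1+\gamma)\nabla u-(x\cdot\nabla)\nabla u$ shows that
\begin{equation}\label{locv}
\|\nabla v\|_{L^2(\Omega_2)}\le Ct^{-1}\bigl(1+E[w]^{1/2}\bigr).
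\end{equation}
For $t_0\le t\le M^\delta$, we thus obtain from \eqref{ww} and \eqref{h2}
\[
E[w](t)\le C+C\int_{t_0}^t\bigl(1+E[w](s)^{1/2}\bigr)\frac{ds}s .
\]
Hence $E[w]^{1/2}\le C\log t$.

Next, $w_2=(1-\zeta)Ou$ satisfies the Dirichlet condition and
\[
\Box w_2+g_M'(v)\pa_tw_2=[\Delta,\zeta]Ou .
\]
The right-hand side is supported in $B_2$ and bounded in $L^2$. By \eqref{locv}, $\frac d{dt}E[w_2]\le Ct^{-1}\log t$. Together with \eqref{h2}, this proves \eqref{vf} for the truncated problem when $t\le M^\delta$.

Finally, $\|g_M(v)-g(v)\|\le CM^{-\delta}$ along the truncated solution. By the monotonicity of $g$, the truncated solutions therefore converge to $u$ in the energy norm as $M\to\infty$, locally uniformly in time. Thus \eqref{vf} holds for $u$ and all $t\ge t_0$.

\subsection{Estimate of the nonlinearity}
Let $e=|\pa u|^2/2$ and $E=E[u]$. By \eqref{enid} and the divergence theorem,
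\[
-t\|v\|_{L^q}^q=tE'=\int\pa u\cdot S\pa u\,dx+nE-\int_{\pa\Omega}(x\cdot\nu)e\,dS .
\]
Hence \eqref{vf} and the trace theorem give
\begin{equation}\label{tq}
t\|v\|_{L^q}^q\le C\log t .
\end{equation}

We now argue as Klainerman and Sideris \cite{KS}, but keep the nonlinearity on the left-hand side. We have $Sv=t\pa_tv+r\pa_rv$ and $S\pa_ru=t\pa_rv+r\pa_r^2u$. Eliminating $\pa_tv$ and $\pa_r^2u$ from the equation, we find
\[
\frac{t^2-r^2}t\,\pa_rv+rg(v)=S\pa_ru-\frac rt\,Sv+r(\Delta u-\pa_r^2u).
\]
Since $r|\Delta u-\pa_r^2u|\le C(|\nabla u|+\sum|\nabla Ou|)$, the norm of the right-hand side is at most $C\log t$. We square the left-hand side and integrate. The cross term is
\[
\frac2q\int\frac{r(t^2-r^2)}t\,\pa_r|v|^q\,dx=-\frac2q\int\frac{nt^2-(n+2)r^2}t\,|v|^q\,dx,
\]
which is $O(\log t)$ by \eqref{tq}. Therefore $\|\sigma\pa_rv\|\le C\log t$. The identity $t\,Ov=OSu-r\pa_rOu$ controls the angular derivatives. Altogether,
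\[
\|v\|+\|\sigma\pa_rv\|+\|t\nabla_{\!\omega}v\|\le C\log t .
\]

Extend $v$ by zero to $\Ob$. We apply the embedding $H^1\subset L^{2p}$ on the ball $\{r\le t/2\}$, rescaled to unit size. We apply it also on the shells in $\{r\ge t/2\}$ where $\sigma$ is comparable to $2^k$, each rescaled to $[1,2]\times S^{n-1}$. Summing over $k$, we get
\[
\bigl\|(t^{n-1}\sigma)^{(p-1)/2}g(v)\bigr\|\le C(\log t)^p .
\]
Since $p\le3$ and $\sigma\le t$, we have $\sigma\le t^{-b_0}(t^{n-1}\sigma)^{(p-1)/2}$. Consequently
\begin{equation}\label{sg}
\|\sigma g(v)\|\le Ct^{-b_0}(\log t)^p .
\end{equation}

\subsection{Estimates of the tangential derivatives}
Put $\bar\pa u=(v+\pa_ru,\nabla_{\!\omega}u)$, and fix $b$ with $0<b<b_0$. We shall show
\begin{equation}\label{good}
\|\sigma^{-1}\bar\pa u\|\le Ct^{-1}\log t,\qquad\|\bar\pa u\|\le Ct^{-b/2}.
\end{equation}

If $z\in H^1(\Omega)$ vanishes for $\sigma\le1$, then $\|\sigma^{-1}z\|\le2\|\pa_rz\|$. This follows by integrating $z^2r^{n-1}\pa_r(\sigma^{-1})$ by parts along rays, the term on $\pa\Omega$ having the good sign. By \eqref{vf} we get
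\begin{equation}\label{hardy}
\|\sigma^{-1}u\|+\|\sigma^{-1}Su\|+\|\sigma^{-1}Ou\|\le C\log t .
\end{equation}
We have $t(v+\pa_ru)=Su+\sigma\pa_ru$ and $r|\nabla_{\!\omega}u|\le\sum|Ou|$, while $\sigma\ge t/2$ for $r\le t/2$. Thus \eqref{hardy} yields the first estimate in \eqref{good}.

For the second one, let $L_j=t\pa_j+x_j\pa_t$, and consider the conformal energy
\[
Q(t)=\|Su+(n-1)u\|^2+\sum_j\|L_ju\|^2+\sum_{j<k}\|O_{jk}u\|^2 .
\]
Morawetz's identity \cite{Mo} reads
\[
\frac12Q'(t)=(\Box u,Ku)+t\int_{\pa\Omega}(x\cdot\nu)|\pa_\nu u|^2dS,
\]
where
\[
Ku=2tSu-(t^2-r^2)v+(n-1)tu .
\]
The boundary term is nonpositive, and $\|\sigma^{-1}Ku\|\le Ct\log t$ by \eqref{hardy}. Hence \eqref{sg} gives $Q'\le Ct^{1-b}$, so that $Q\le Ct^{2-b}$. Moreover
\[
\frac t2\frac d{dt}\|u\|^2=(u,Su+(n-1)u)-\frac{n-2}2\|u\|^2\le\|u\|\,Q^{1/2},
\]
which implies $\|u\|\le Ct^{1-b/2}$. Therefore $\|Su\|+\sum\|L_ju\|\le Ct^{1-b/2}$. Now
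\[
(t+r)(v+\pa_ru)=Su+\sum_j\frac{x_j}rL_ju,
\]
and $t\nabla_{\!\omega}u$ is the component of the vector $(L_ju)_j$ orthogonal to $x$. This proves the second estimate in \eqref{good}.

\subsection{Decay of the energy}
Let $m$ be the Lipschitz function which equals $0$ on $(-\infty,1]$, equals $1$ on $[2,\infty)$, and is affine in between. Let $R\ge t_0$. Since $e+v\pa_ru=|\bar\pa u|^2/2$, we have
\[
\frac d{dt}\int m(\sigma/R)\,e\,dx\le\frac1{2R}\int_{R\le\sigma\le2R}|\bar\pa u|^2dx,
\]
and $m(\sigma/R)=0$ for $t\le R$. Fix $\beta$ with $0<\beta<b/(2-b)$. We use the second estimate in \eqref{good} for $t\le t_*:=R^{2/(2-b)}$, and the first one for $t\ge t_*$. This gives, uniformly in $t$,
\begin{equation}\label{tail}
\int_{\sigma\ge2R}e\,dx\le CR^{-1}t_*^{1-b}+CRt_*^{-1}(\log t_*)^2\le CR^{-\beta}.
\end{equation}

The set $\{0\le\sigma\le2R\}$ has measure at most $CRt^{n-1}$, and $e\le\frac32v^2+|\bar\pa u|^2$. From H\"older's inequality, \eqref{good} and \eqref{tail} we obtain
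\begin{equation}\label{ode}
E\le CR^{-\beta}+Ct^{-b}+C(Rt^{n-1})^{1-2/q}(-E')^{2/q}.
\end{equation}
Define
\[
a=\frac2{p-1}\cdot\frac\beta{1+\beta},
\]
and use $J$ in the shifted time, which changes it only by a bounded factor. By \eqref{gap} we have $J\le Ct^{(p-1)/2}$, and hence $t^{-b}\le CJ^{-a}$.

Let $A$ be large, and consider a time at which $E\ge AJ^{-a}$. Choose $R=C_1E^{-1/\beta}$ with $C_1$ large. Then the first two terms on the right-hand side of \eqref{ode} can be absorbed, and
\[
-E'\ge cE^{1+1/a}\,t^{-(n-1)(p-1)/2}.
\]
Thus $(E^{-1/a})'\ge c'J'$ at almost every time at which $0<E$ and $E^{-1/a}\le A^{-1/a}J$. It follows that $E\le CJ^{-a}$ for all $t\ge t_0$.

As $b\uparrow b_0$ and $\beta\uparrow b_0/(2-b_0)$, the exponent $a$ tends to
\[
\frac{b_0}{p-1}=\frac n2-\frac1{p-1}.
\]
This completes the proof of Theorem \ref{rate}.\hfill$\qed$

\renewcommand{\theequation}{A.\arabic{equation}}
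\setcounter{equation}{0}
\section*{Appendix A: Proof of Lemma \ref{mult}}

We follow the finite propagation argument of Cheeger, Gromov and Taylor \cite{CGT}. First,
\begin{equation}\label{heat}
\|e^{-t\Lambda^2}\|_{L^1\to L^\infty}\le Ct^{-n/2},\qquad t>0 .
\end{equation}
For the Dirichlet condition this follows by comparison with the heat kernel of $\R^n$. For the Neumann condition it follows from Nash's inequality
\[
\|f\|^{2+4/n}\le C\|\nabla f\|^2\|f\|_{L^1}^{4/n},\qquad f\in H^1(\Omega)\cap L^1(\Omega).
\]
To obtain the latter from the case of $\R^n$, let $c$ be the mean value of $f$ on a connected smooth bounded neighborhood of $\Ob$ intersected with $\Omega$. Extend $f-c$ into $\Ob$ by reflection and cut-off, and add $c$ again. By the Poincar\'e inequality, this extension increases $\|\nabla f\|$ and $\|f\|_{L^1}$ by at most a constant factor.

Writing $(1+\lam^{-2}\Lambda^2)^{-n}$ as a Laplace integral of the heat semigroup, we see from \eqref{heat} that its norm from $L^2$ to $L^\infty$ is at most $C\lam^{n/2}$. Hence, for any Borel function $m$, the kernel of $m(\Lambda/\lam)$ is bounded by
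\begin{equation}\label{kerb}
C\lam^n\sup_{\mu\ge0}\jb{\mu}^{4n}|m(\mu)| .
\end{equation}
Taking $m=\chi$, we get the lemma for $\lam|x-y|\le2$.

Next write $\chi(\mu)=(2\pi)^{-1/2}\int\widehat\chi(s)\cos(s\mu)\,ds$. The kernel of $\cos(s\Lambda/\lam)$ is supported in $\{\lam|x-y|\le|s|\}$. Let $\theta$ be smooth and even, with $\theta(s)=0$ for $|s|\le1/2$ and $\theta(s)=1$ for $|s|\ge1$. For $R\ge1$, the kernel of $\chi(\Lambda/\lam)$ agrees on $\{\lam|x-y|>R\}$ with that of $m_R(\Lambda/\lam)$, where
\[
m_R(\mu)=(2\pi)^{-1/2}\int\theta(s/R)\widehat\chi(s)\cos(s\mu)\,ds .
\]
Since $\widehat\chi$ is a Schwartz function, $|m_R(\mu)|\le CR^{-n-1}\jb{\mu}^{-4n}$. Applying \eqref{kerb} for dyadic $R$, we obtain the lemma.\hfill$\qed$

\begin{thebibliography}{99}

\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor,
{\it Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds},
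J. Differential Geom. {\bf 17} (1982), 15--53.

\bibitem{Da} M.~Daoulatli,
{\it Energy decay rates for solutions of the wave equations with nonlinear damping in exterior domain},
J. Differential Equations {\bf 264} (2018), 4260--4302.

\bibitem{DHY} B.~Ding, F.~Hou and H.~Yin,
{\it The sharp lifespan of small data smooth solutions to 2-D quadratic quasilinear wave equations in exterior domains},
arXiv:2606.13996.

\bibitem{GS} G.~Garrig\'os and A.~Seeger,
{\it Characterizations of Hankel multipliers},
Math. Ann. {\bf 342} (2008), 31--68.

\bibitem{HY} F.~Hou and H.~Yin,
{\it Almost global solutions of 2-D quadratic quasilinear wave equations in exterior domains without the second null condition},
arXiv:2611.01471.

\bibitem{HYY} F.~Hou, H.~Yin and M.~Yuan,
{\it Global smooth solutions of 2-D quadratic quasilinear wave equations with null conditions in exterior domains},
arXiv:2411.06984.

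\bibitem{HYY2} F.~Hou, H.~Yin and M.~Yuan,
{\it Long time smooth solutions of 2-D quadratic quasilinear wave equations in exterior domains with Neumann boundary conditions},
arXiv:2602.14019.

\bibitem{KMaS} S.~Katayama, A.~Matsumura and H.~Sunagawa,
{\it Energy decay for systems of semilinear wave equations with dissipative structure in two space dimensions},
NoDEA Nonlinear Differential Equations Appl. {\bf 22} (2015), 601--628.

\bibitem{KMuS} S.~Katayama, D.~Murotani and H.~Sunagawa,
{\it The energy decay and asymptotics for a class of semilinear wave equations in two space dimensions},
J. Evol. Equ. {\bf 12} (2012), 891--916.

\bibitem{KSS} M.~Keel, H.~Smith and C.~D.~Sogge,
{\it Almost global existence for quasilinear wave equations in three space dimensions},
J. Amer. Math. Soc. {\bf 17} (2004), 109--153.

\bibitem{KS} S.~Klainerman and T.~C.~Sideris,
{\it On almost global existence for nonrelativistic wave equations in 3D},
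Comm. Pure Appl. Math. {\bf 49} (1996), 307--321.

\bibitem{Kubo07} H.~Kubo,
{\it Asymptotic behavior of solutions to semilinear wave equations with dissipative structure},
Discrete Contin. Dyn. Syst., Suppl. (2007), 602--613.

\bibitem{Kubo12} H.~Kubo,
{\it Almost global existence for nonlinear wave equations in an exterior domain in two space dimensions},
arXiv:1204.3725.

\bibitem{LP} P.~D.~Lax and R.~S.~Phillips,
``Scattering theory'', Academic Press, New York, 1967.

\bibitem{LS} J.-L.~Lions and W.~A.~Strauss,
{\it Some non-linear evolution equations},
Bull. Soc. Math. France {\bf 93} (1965), 43--96.

\bibitem{Mat} T.~Matsuyama,
{\it Asymptotics for the nonlinear dissipative wave equation},
Trans. Amer. Math. Soc. {\bf 355} (2003), 865--899.

\bibitem{MM} K.~Mochizuki and T.~Motai,
{\it On energy decay-nondecay problems for wave equations with nonlinear dissipative term in $\R^N$},
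J. Math. Soc. Japan {\bf 47} (1995), 405--421.

\bibitem{Mo} C.~S.~Morawetz,
{\it The limiting amplitude principle},
Comm. Pure Appl. Math. {\bf 15} (1962), 349--361.

\bibitem{MoM} T.~Motai and K.~Mochizuki,
{\it On asymptotic behaviors for wave equations with a nonlinear dissipative term in $\R^N$},
Hokkaido Math. J. {\bf 25} (1996), 119--135.

\bibitem{RR} M.~M.~Rao and Z.~D.~Ren,
``Theory of Orlicz spaces'', Marcel Dekker, New York, 1991.

\bibitem{Shao} K.~Shao,
{\it Criteria of the existence of global solutions to semilinear wave equations with first-order derivatives on exterior domains},
arXiv:2412.05544.

\bibitem{Sh} N.~A.~Shenk,
{\it Eigenfunction expansions and scattering theory for the wave equation in an exterior region},
Arch. Rational Mech. Anal. {\bf 21} (1966), 120--150.

\bibitem{ST} Y.~Shibata and Y.~Tsutsumi,
{\it On a global existence theorem of small amplitude solutions for nonlinear wave equations in an exterior domain},
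Math. Z. {\bf 191} (1986), 165--199.

\bibitem{TY} G.~Todorova and B.~Yordanov,
{\it The energy decay problem for wave equations with nonlinear dissipative terms in $\R^n$},
Indiana Univ. Math. J. {\bf 56} (2007), 389--416.

\bibitem{Va} B.~R.~Vainberg,
``Asymptotic methods in equations of mathematical physics'', Gordon and Breach, New York, 1989.

\bibitem{Wang} C.~Wang,
{\it The Glassey conjecture for nontrapping obstacles},
arXiv:1312.7433.

\bibitem{Wi} C.~H.~Wilcox,
``Scattering theory for the d'Alembert equation in exterior domains'',
Lecture Notes in Math. 442, Springer-Verlag, Berlin, 1975.

\bibitem{Ya} K.~Yajima,
{\it The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators},
J. Math. Soc. Japan {\bf 47} (1995), 551--581.

\end{thebibliography}
\end{document}
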